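\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\renewcommand{\epsilon}{\varepsilon}
\def\ZZ{{\mathbf Z}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\CC{{\mathbf C}}
\def\EE{{\mathbf E}}
\def\PP{{\mathbf P}}
\def\Qb{\overline{\QQ}}
\def\cW{\mathcal{W}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{setting}[lemma]{Setting}

\begin{document}

\title{Limits of entropies of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

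\begin{abstract}
We prove that the asymptotic entropy of a random walk on a finitely generated, completely reducible subgroup of $\GL_d(\CC)$ is jointly continuous in the marked group and in the step distribution, under a bound on second moments. No discreteness or algebraicity is assumed. We deduce that, for fixed $d$ and $r$, the entropies of the simple random walks on all such groups with at most $r$ generators form a well-ordered set.
\end{abstract}

\thanks{2020\,\emph{Mathematics Subject Classification}.
Primary 60B15; Secondary 20F69, 20G20, 11G50.}

\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on a finitely generated group, with finite Shannon entropy $H(\mu)$. The \emph{asymptotic entropy} of $\mu$, introduced by Avez \cite{Avez}, is
$$h(\mu)=\lim_{n\to\infty}\frac{H(\mu^{*n})}{n}=\inf_{n\geq 1}\frac{H(\mu^{*n})}{n}.$$
It measures the rate at which the random walk spreads out, and it vanishes exactly when the Poisson boundary is trivial (see \cite{KV}).

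If $\mu$ has finite support, then $H(\mu^{*n})$ depends only on the weights of $\mu$ and on the short relations in the group. Hence $h$ is upper semicontinuous in the measure and in the group. Lower semicontinuity is the real problem, since it requires bounding $h$ from below after observing the walk for a finite time. For a fixed group, this continuity problem was studied by Erschler in \cite{Erschler}. It was solved for hyperbolic groups by Erschler and Kaimanovich \cite{EK} (see also \cite{GMM}). The closest earlier work is that of Frisch and Silva \cite{FrS}, who proved continuity for many wreath products, and also whenever the Poisson boundary has a model on which the harmonic measure varies continuously. The latter applies to acylindrically hyperbolic groups and to some linear groups, such as discrete Zariski dense subgroups of $\SL_d(\RR)$.

A second question concerns the set of values of $h$. Fujiwara and Sela \cite{FuS} showed that the exponential growth rates of a hyperbolic group form a well-ordered set, and that each rate comes from only finitely many generating sets, up to automorphism. One can ask whether entropy behaves in the same way.

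We answer both questions for the \emph{completely reducible} subgroups of $\GL_d(\CC)$, that is, those for which $\CC^d$ is a direct sum of irreducible representations. This class contains every Zariski dense subgroup of a complex reductive group, whether or not it is discrete or has algebraic entries.

The main theorem (Theorem~\ref{limit}) states that if completely reducible subgroups of $\GL_d(\CC)$ converge as marked groups, and if step distributions with bounded second moments converge to a generating one, then the entropies converge. In particular, entropy is continuous on each finitely generated completely reducible group. We deduce that the entropies of the simple random walks on all these groups, with a bounded number of generators, satisfy the Descending Chain Condition (Corollary~\ref{DCC}). Moreover, for a fixed nondegenerate step distribution, each value is taken by only finitely many marked subgroups of $\GL_d(\CC)$ with trivial amenable radical (Theorem~\ref{finite}). The convergence theorem fails without complete reducibility, and the chain condition fails without the bound on the number of generators. We do not decide whether entropy is continuous on a fixed linear group that is not completely reducible.

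Given a sequence of groups, we form its generic limit, a linear group that maps onto almost all terms of a subsequence. The entropy of the limit bounds the entropies of these terms from above, so convergence rules out strictly decreasing sequences. This is the role of limit groups in \cite{FuS}; the name ``generic limit'' comes from the analogous construction for power series in \cite{Kollar} and \cite{dFEM}. To prove convergence we specialize to number fields. Their degrees are unbounded, so counting group elements in adelic balls gives no uniform estimate. Instead, we combine Breuillard's height gap theorem \cite{Breuillard} with the product formula to show that a distant position of the walk, together with a short random segment, usually determines an earlier position exactly. Section~2 contains the estimates on heights of random products, and Section~3 contains the main theorems.

\section{Basics of entropy and heights}

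Let $\Gamma$ be a finitely generated group, with a word length $|\cdot|$. We say that probability measures $\mu_j$ on $\Gamma$ converge \emph{admissibly} to a probability measure $\mu$ if $\mu_j(g)\to\mu(g)$ for every $g$, the second moments $\sum_g|g|^2\mu_j(g)$ are bounded, and $\supp\mu$ generates $\Gamma$ as a group. The measures need not be symmetric. Note that $\mu_j^{*n}\to\mu^{*n}$ in total variation for each $n$.

We write $Z_n=X_1\cdots X_n$ for the random walk with a given step distribution. Applying $-x\log x\leq ax+e^{-a}$ with $a=C|g|$, for $C$ large, gives
\begin{equation}\label{eq_moment}
H(Z)\leq C(\EE|Z|+1)
\end{equation}
for every random element $Z$ of $\Gamma$. For the $\mu$-walk we have $H(Z_n\mid Z_N)=H(Z_n)+H(Z_{N-n})-H(Z_N)$, and $H(Z_N)-H(Z_{N-1})$ decreases to $h(\mu)$ (see \cite{KV}). Therefore
\begin{equation}\label{eq_KV}
H(\mu^{*n})-nh(\mu)=\lim_{N\to\infty}H(Z_n\mid Z_N).
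\end{equation}

The next lemma is standard. Its second part is an Abramov-type formula; see \cite{Forghani} for a general version.

\begin{lemma}\label{lem_basic}
Suppose that $\mu_j\to\mu$ admissibly on $\Gamma$.
\begin{enumerate}
\item[i)] $H(\mu_j^{*n})\to H(\mu^{*n})$ for every $n$.
\item[ii)] Let $\Gamma_0\subseteq\Gamma$ be a normal subgroup of finite index $q$. There are measures $\mu'_j$ on $\Gamma_0$, defined for large $j$ and converging admissibly to a measure $\mu'$ with $\mu'(1)>0$, such that for every homomorphism $\varphi$ defined on $\Gamma$ we have
$$h(\varphi_*\mu'_j)=\tfrac q2\,h(\varphi_*\mu_j)\quad\text{and}\quad h(\varphi_*\mu')=\tfrac q2\,h(\varphi_*\mu).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality used for (\ref{eq_moment}) and the bound on second moments show that the terms with $|g|>R$ contribute to $H(\mu_j^{*n})$ an amount that tends to $0$ as $R\to\infty$, uniformly in $j$. This gives i).

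For ii), toss a fair coin, and accordingly let $\tau$ be either $0$ or the first return time to $\Gamma_0$. Let $\mu'_j$ and $\mu'$ be the laws of $Z_\tau$. For large $j$ the walk on $\Gamma/\Gamma_0$ is irreducible, so $\EE\tau=q/2$, and $\tau$ has exponential tails uniformly in $j$. Hence $\mu'_j\to\mu'$. The second moments are bounded, since the $L^2$-norm of $|Z_\tau|$ is at most $\sum_i(\EE|X_i|^2)^{1/2}\PP(\tau\geq i)^{1/2}$, and word lengths on $\Gamma_0$ and $\Gamma$ are comparable.

Let $P$ be the monoid generated by $\supp\mu$. The group $\Gamma_1$ generated by $\supp\mu'$ is the one generated by $P\cap\Gamma_0$. For $s\in\supp\mu$ and $u\in P\cap\Gamma_0$, it contains $sus^{-1}=(sus^{q-1})s^{-q}$, and similarly $s^{-1}us$. So $\Gamma_1$ is normal. Since $s^q\in\Gamma_1$, the monoid $P$ maps onto $\Gamma/\Gamma_1$, and it follows that $\Gamma_1=\Gamma_0$.

Finally, let $\tau_n$ be the $n$-th iterate of $\tau$, and put $t=\lfloor qn/2\rfloor$. Wald's identity gives $\EE|Z_t^{-1}Z_{\tau_n}|\leq\EE|X_1|\cdot\EE|\tau_n-t|=O(\sqrt n)$. By (\ref{eq_moment}), the entropies of $\varphi(Z_t)$ and $\varphi(Z_{\tau_n})$ differ by $O(\sqrt n)$.
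\end{proof}

We now fix notation for heights. Let $F$ be a number field. For each place $v$ we use the absolute value extending the standard one on $\QQ$, and we write
$$\int f_v\,dv=\sum_v\frac{[F_v:\QQ_v]}{[F:\QQ]}\,f_v.$$
On vectors, $\|\cdot\|_v$ is the Euclidean norm if $v$ is archimedean, and the maximum norm otherwise. On matrices it is the operator norm. For a vector or a matrix $x$ we put $\hgt(x)=\int\log^+\|x\|_v\,dv$, which does not depend on $F$. A tuple is regarded as the vector of all its entries. The product formula gives
\begin{equation}\label{eq_product}
\int\log\|x\|_v\,dv\geq 0\quad\text{for }x\neq 0.
\end{equation}
If $\Phi$ is a fixed list of rational functions over $\QQ$, then
\begin{equation}\label{eq_functorial}
\hgt(\Phi(x))\leq C_\Phi(\hgt(x)+1)
\end{equation}
whenever the denominators do not vanish at $x$. For $g\in\SL_D(F_v)$ we have $\|g\|_v\geq 1$ and $\|g^{-1}\|_v\leq\|g\|_v^{D-1}$.

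For a finite set $\Sigma\subset\SL_D(F)$, the joint spectral radius at $v$ is
$$R_v(\Sigma)=\lim_{k\to\infty}\max_{u\in\Sigma^k}\|u\|_v^{1/k}=\inf_k\max_{u\in\Sigma^k}\|u\|_v^{1/k}.$$
The \emph{normalized height} of $\Sigma$ is $\widehat{\hgt}(\Sigma)=\int\log R_v(\Sigma)\,dv$. It is invariant under conjugation.

\begin{theorem}[Breuillard \cite{Breuillard}]\label{gap}
For every $D$ there is $\epsilon_D>0$ such that $\widehat{\hgt}(\Sigma)\geq\epsilon_D$ for every finite set $\Sigma\subset\SL_D(\Qb)$ generating a group that is not virtually solvable.
\end{theorem}

In the rest of this section $G$ is a connected split simple group of adjoint type over $\QQ$, embedded in $\SL(V)$, where $V$ is its Lie algebra. Every irreducible representation of $G$ is defined over $\QQ$, and we fix a rational basis in each. A statement of the following kind also appears in \cite{Breuillard}.

\begin{lemma}\label{lem_conjugate}
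For every $r$ there is $C$ such that each $s\in G(\Qb)^r$ generating a Zariski dense subgroup has a $G(\Qb)$-conjugate $s'$ with $\hgt(s')+1\leq C\,\widehat{\hgt}(s)$.
\end{lemma}

\begin{proof}
Let $X$ be a locally closed subvariety of an affine space, and let $\Phi$ be a polynomial map on $X$, both over $\QQ$. We claim that every $y\in\Phi(X(\Qb))$ has a preimage of height at most $C(\hgt(y)+1)$. Indeed, take a component of the closure of the image, choose a closed point in the fiber over its generic point, and spread it out. On a nonempty open subset of this component, every $y$ then has a preimage whose coordinates satisfy monic equations with coefficients given by fixed rational functions of $y$. This gives the bound on that subset, and the claim follows by Noetherian induction.

Now let $X\subset G^r$ consist of the tuples acting absolutely irreducibly on $V$. Let $\Phi$ list the traces of all positive words of length at most $M$, where $M$ is so large that these traces separate the $\GL(V)$-conjugacy classes of irreducible tuples (see \cite{Procesi}). The eigenvalues of a word of length $k$ in $s$ have absolute value at most $R_v(s)^k$, so $\hgt(\Phi(s))\leq M\,\widehat{\hgt}(s)+C$. We obtain $s'=\gamma s\gamma^{-1}\in G(\Qb)^r$, with $\gamma\in\GL(V)$ and $\hgt(s')\leq C(\widehat{\hgt}(s)+1)$.

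By density, $\gamma$ normalizes $G$. After applying to $s'$ one of finitely many fixed representatives of the outer automorphisms of $G$, we may assume that $s'$ is $G(\Qb)$-conjugate to $s$. The bound persists by (\ref{eq_functorial}), and Theorem~\ref{gap} absorbs the additive constants.
\end{proof}

\begin{setting}\label{setting}
Let $\mu_j\to\mu$ admissibly on $\Gamma$, with $\mu(1)>0$. Fix a finite set $S\subseteq\supp\mu$ that contains $1$ and generates $\Gamma$, and let $|\cdot|$ be the word length for $S\cup S^{-1}$. Let $\pi\colon\Gamma\to G(\CC)$ have Zariski dense image, and let $\pi_j\colon\Gamma\to G(\Qb)$ be homomorphisms such that:
\begin{enumerate}
\item[a)] If $\pi(g)\neq 1$, then $\pi_j(g)\neq 1$ for large $j$.
\item[b)] If $W$ is an irreducible representation of $G$, and $T\subset\Gamma$ is a finite set such that $\pi(T)$ spans $\End(W)$, then $\pi_j(T)$ spans $\End(W)$ for large $j$.
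\end{enumerate}
\end{setting}

We work in this setting until the end of the section. For large $j$ the group $\pi_j(\Gamma)$ is Zariski dense. Indeed, it is irreducible on $V$ by b) and Burnside's theorem, so the Lie algebra of its closure is $0$ or $V$. By Jordan's theorem, there is $J\geq 1$ such that $J$-th powers commute in every finite subgroup of $G$. They do not all commute in the dense group $\pi(\Gamma)$, so a) shows that $\pi_j(\Gamma)$ is infinite for large $j$.

We may therefore conjugate $\pi_j$ so that the tuple $\pi_j(S)$ satisfies the bound in Lemma~\ref{lem_conjugate}. This affects neither a) and b) nor any entropy. Let $F=F_j$ be a number field with $\pi_j(\Gamma)\subseteq G(F)$.

Let $\cW$ be the finite set of irreducible constituents of the representations $\bigwedge^kV$ and $\End(V)$. Here we regard $\End(V)$ as a right module through $y\mapsto g^{-1}yg$, so in coordinates $G$ acts on row vectors. Let $\ell_v$ be the maximum of $\log\|\pi_j(s)^{\pm1}\|_v$ over $s\in S$ and over the representations in $\cW$, and put
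$$\ell=1+\int\ell_v\,dv.$$
These numbers depend on $j$, and $\ell$ may be unbounded. \emph{All constants denoted by $C$ or $c$ are positive and independent of $j$ and $v$.}

A nontrivial $W\in\cW$ is faithful, so the matrix entries in $V$ are polynomials in those in $W$. Hence the normalized height in $V$ is at most a constant times the one in $W$. With Lemma~\ref{lem_conjugate} and (\ref{eq_functorial}), this gives
\begin{equation}\label{eq_scale}
\ell\leq C\,\widehat{\hgt}_W(\pi_j(S))\quad\text{for every nontrivial }W\in\cW.
\end{equation}

From now on $Z_n$ is the $\mu_j$-walk and $Y_n=\pi_j(Z_n)$. Note that $\EE|Z_n|^2\leq Cn^2$. In the next three statements we fix $W\in\cW$, of dimension $D$, and identify elements of $G$ with their matrices in $W$. The first is a variant of a classical argument of Furstenberg \cite{Furstenberg}.

\begin{lemma}\label{lem_subspace}
As $n\to\infty$, the mass that $\pi_*\mu^{*n}$ gives to a proper linear subspace of $\End(W)$ tends to $0$, uniformly in the subspace.
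\end{lemma}

\begin{proof}
Put $\nu_n=\pi_*\mu^{*n}$, and let $q_k(n)$ be the supremum of $\nu_n(U)$ over the complex subspaces $U$ of dimension $k$. The identity
\begin{equation}\label{eq_convolution}
\nu_{n+t}(U)=\sum_g\mu^{*t}(g)\,\nu_n(\pi(g)^{-1}U)
\end{equation}
shows that $q_k(n)$ is nonincreasing in $n$. Also $q_0(n)=0$. Suppose that the lemma fails, and let $k<D^2$ be minimal with $q=\lim_nq_k(n)>0$. Put $M=\lceil4/q\rceil$. Two distinct $k$-dimensional subspaces meet in a set of mass at most $q_{k-1}(n)$, which tends to $0$. So for large $n$, fewer than $M$ such subspaces have $\nu_n$-mass at least $q/2$.

Choose $U$ of dimension $k$ with $\nu_{n+M}(U)\geq q-1/n$. Every mass on the right of (\ref{eq_convolution}) is at most $q+o(1)$. Hence, for large $n$, we have $\nu_n(\pi(g)^{-1}U)\geq q/2$ for all $g\in S^M$. The sets $\{\pi(g)^{-1}U\mid g\in S^i\}$, for $0\leq i\leq M$, increase with $i$ and have fewer than $M$ elements. Two consecutive ones coincide, so $U$ has a finite $\Gamma$-orbit. Since $G$ is connected and $\pi(\Gamma)$ is dense, $U$ is stable under left multiplication by $G$. By Burnside's theorem it is a proper left ideal of $\End(W)$. It thus contains no invertible matrix, contradicting $\nu_{n+M}(U)>0$.
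\end{proof}

\begin{lemma}\label{lem_cancel}
For every $\epsilon>0$ there are $L$ and $C_\epsilon$ with the following property. For large $j$ there are numbers $K_v\geq 0$, with $\int K_v\,dv\leq C_\epsilon\ell$, such that for every $v$ and all nonzero matrices $A$, $B$ over $F_v$ of compatible sizes,
$$\PP\big(\|AY_LB\|_v<e^{-K_v}\|A\|_v\|B\|_v\big)\leq\epsilon.$$
\end{lemma}

\begin{proof}
Choose $L$ such that the masses in Lemma~\ref{lem_subspace} are at most $\epsilon/3$, and a finite set $T\subset\Gamma$ with $\mu^{*L}(T)\geq1-\epsilon/3$. Call $T'\subseteq T$ a basis if $(\pi(g))_{g\in T'}$ is a basis of $\End(W)$. For large $j$, condition b) lets us write each elementary matrix $E_{ab}$ as a linear combination of $(\pi_j(g))_{g\in T'}$, for each basis $T'$. Let $z$ be the vector of all the resulting coefficients. By Cramer's rule and (\ref{eq_functorial}), $\hgt(z)\leq C_\epsilon\ell$. Put $K_v=\log^+\|z\|_v$, and add $3\log D$ if $v$ is archimedean.

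We have $\max_{a,b}\|AE_{ab}B\|_v\geq\|A\|_v\|B\|_v$ if $v$ is finite, and the same holds with a factor $1/D$ if $v$ is archimedean. Hence the set of $g\in T$ with $\|A\pi_j(g)B\|_v<e^{-K_v}\|A\|_v\|B\|_v$ contains no basis, and its $\mu^{*L}$-mass is at most $\epsilon/3$. We conclude because $\mu_j^{*L}\to\mu^{*L}$ in total variation.
\end{proof}

Let $\lambda_v=\lim_n\frac1n\EE\log\|Y_n\|_v$ be the top Lyapunov exponent in $W$ at $v$. It depends on $j$.

\begin{proposition}\label{prop_LLN}
With this notation, the following hold.
\begin{enumerate}
\item[i)] For every $\delta>0$ there are $n_0$ and $j_0$ such that for $n\geq n_0$ and $j\geq j_0$,
$$\int\sup_A\ \EE\left|\log\frac{\|AY_n\|_v}{\|A\|_v}-n\lambda_v\right|dv\leq\delta n\ell,$$
where $A$ runs over the nonzero matrices over $F_v$ with $D$ columns.
\item[ii)] If $W$ is nontrivial, then $\int\lambda_v\,dv\geq c\ell$ for large $j$.
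\end{enumerate}
\end{proposition}

\begin{proof}
We omit $v$ from the norms, and put $a_{m,v}=\EE\log\|Y_m\|$. For i), consider the nonnegative random variable
$$\log\|A\|+\log\|Y_m\|-\log\|AY_m\|,$$
and let $\Delta_v$ be the supremum over $A$ of its expectation. The variable is always at most $2|Z_m|\ell_v$. For $m\geq L$, write $Y_m=Y_LB$ and apply Lemma~\ref{lem_cancel} conditionally on $B$. Outside an event of probability at most $\epsilon$, the variable is at most $K_v+|Z_L|\ell_v$. By the Cauchy--Schwarz inequality,
$$\Delta_v\leq K_v+CL\ell_v+C\sqrt{\epsilon}\,m\ell_v,$$
with $C$ independent of $\epsilon$. Choosing first $\epsilon$ and then $m$, we get $\int\Delta_v\,dv\leq\delta m\ell/4$ for large $j$.

Write $Y_{km}=B_1\cdots B_k$, with independent blocks of length $m$. By telescoping,
$$\sum_{i=1}^k\log\|B_i\|-\log\frac{\|AY_{km}\|}{\|A\|}$$
is nonnegative and has expectation at most $k\Delta_v$. Taking $A=1$ and $k\to\infty$ gives $0\leq a_{m,v}-m\lambda_v\leq\Delta_v$. The sum $\sum_i\log\|B_i\|$ has standard deviation at most $C\sqrt k\,m\ell_v$. Thus, for $k=\lfloor n/m\rfloor$, the integrand in i) is at most
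$$2k\Delta_v+C\sqrt k\,m\ell_v+Cm\ell_v,$$
where the last term accounts for the final $n-km$ steps. This proves i).

For ii), fix $\epsilon=1/(4D)$ and the corresponding $L$ and $K_v$. For $A,B\in\SL_D(F_v)$ we always have
$$\log\|AY_LB\|\geq\log\|A\|-|Z_L|\ell_v-(D-1)\log\|B\|.$$
Using this on the exceptional event of Lemma~\ref{lem_cancel}, we obtain
$$\EE\log\|AY_LB\|\geq\log\|A\|+\tfrac34\log\|B\|-K_v-C\ell_v.$$
Hence $a_{n+L+m,v}\geq a_{n,v}+\frac34a_{m,v}-K_v-C\ell_v$ for all $n$ and $m$, and so
\begin{equation}\label{eq_drift}
(L+m)\lambda_v\geq\tfrac34a_{m,v}-K_v-C\ell_v.
\end{equation}

It remains to make $a_{m,v}$ large. Fix $k\geq1$. For each $v$ there is $u\in\pi_j(S)^k$ with $\log\|u\|\geq k\log R_v$, where $R_v=R_v(\pi_j(S))$. Let $\alpha>0$ be a lower bound for $\mu_j$ on $S$, valid for large $j$, and choose $t$ with $(1-\alpha^k)^t\leq1/2$. Put $m=t(k+L)+L$, and cut $Y_m$ into blocks of lengths $L,k,L,\ldots,k,L$. With probability at least $1/2$, some block of length $k$ equals $u$.

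On this event, condition on all blocks except the two adjacent to the first such block. Then $Y_m=AY'uY''B$, where $Y'$ and $Y''$ are independent copies of $Y_L$ and $\|A\|,\|B\|\geq1$. Two applications of Lemma~\ref{lem_cancel} give $\log\|Y_m\|\geq\log\|u\|-2K_v$ with conditional probability at least $1/2$. As $\log\|Y_m\|\geq0$, it follows that
$$a_{m,v}\geq\tfrac14(k\log R_v-2K_v).$$
Integrating (\ref{eq_drift}), we find $(L+m)\int\lambda_v\,dv\geq\frac{3k}{16}\widehat{\hgt}_W(\pi_j(S))-C\ell$, with $C$ independent of $k$. By (\ref{eq_scale}), the right-hand side is at least $\ell$ for a suitable $k$ independent of $j$.
\end{proof}

We draw two consequences. Let $M_v$ be the symmetric space of $\SL(V)(\CC)$ if $v$ is archimedean, and the Bruhat--Tits building of $\SL(V)(F_v)$ otherwise. This is a CAT(0) space with a standard base point $o_v$. We normalize its metric so that $\dist(o_v,go_v)$ is the Euclidean norm of $\kappa_v(g)$, the decreasing list of logarithms of the singular values of $g$. The first consequence is a uniform form of the ray approximation of \cite{Kaimanovich1} and \cite{KM}.

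\begin{lemma}\label{lem_track}
Given $k$ and $\eta>0$, there are $n_0$ and $j_0$ with the following property. If $j\geq j_0$ and $n_0\leq t_0\leq\cdots\leq t_k$, then for infinitely many $N$ there are random points $p_{i,v}\in M_v$, depending only on $Y_N$, such that
$$\EE\int\dist(Y_{t_i}o_v,p_{i,v})\,dv\leq\eta t_k\ell\quad\text{for }0\leq i\leq k.$$
\end{lemma}

\begin{proof}
By Kingman's theorem, $\kappa_v(Y_n)/n$ converges in $L^1$ to a constant vector. Let $\theta_v$ be its norm. The sum of the first $i$ entries of $\kappa_v(g)$ is $\log\|\bigwedge^ig\|_v$. This differs from the maximum of $\log\|g\|_v$ over the constituents of $\bigwedge^iV$ by an error coming from a fixed rational change of basis, and the integral of that error is bounded. So Proposition~\ref{prop_LLN} i) shows that for any $\delta>0$, and for large $t$ and $j$,
\begin{equation}\label{eq_speed}
\int\EE\,|\dist(o_v,Y_to_v)-t\theta_v|\,dv\leq\delta t\ell.
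\end{equation}

For $N\geq t_k$ put
$$a_{i,v}=\dist(o_v,Y_{t_i}o_v),\quad b_{i,v}=\dist(Y_{t_i}o_v,Y_No_v),\quad r_v=\dist(o_v,Y_No_v),$$
and let $u_{i,v}=a_{i,v}+b_{i,v}-r_v\geq0$. With $f_v(n)=\EE\dist(o_v,Y_no_v)$, we have
$$\EE u_{i,v}=f_v(t_i)+f_v(N-t_i)-f_v(N).$$
The Ces\`aro means of this sequence in $N$ converge to $f_v(t_i)-t_i\theta_v$. Only finitely many places contribute, so (\ref{eq_speed}) gives $\sum_i\int\EE u_{i,v}\,dv\leq2(k+1)\delta t_k\ell$ for infinitely many $N$.

We drop the indices for a moment. Let $y=Y_{t_i}o_v$, and let $y'$ be the point of $[o_v,Y_No_v]$ at distance $\min(a,r)$ from $o_v$. We claim that $\dist(y,y')^2\leq2au$. If $0<a\leq r$, comparison with a Euclidean triangle gives
$$\dist(y,y')^2\leq\frac{a(b^2-(r-a)^2)}{r}=\frac{au(b+r-a)}{r}\leq2au.$$
If $a>r$, then $\dist(y,y')=b\leq\min(u,2a)$. The case $a=0$ is trivial.

Let $p_{i,v}$ be the point of the same segment at distance $\min(t_i\theta_v,r_v)$ from $o_v$. Then
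$$\dist(Y_{t_i}o_v,p_{i,v})\leq\sqrt{2a_{i,v}u_{i,v}}+|a_{i,v}-t_i\theta_v|.$$
Since $\int\EE a_{i,v}\,dv\leq Ct_k\ell$, the Cauchy--Schwarz inequality bounds the expectation in the statement by $\big(C\sqrt{(k+1)\delta}+\delta\big)t_k\ell$. Now take $\delta$ small.
\end{proof}

The second consequence says that a long random path is not moved a short distance by any nontrivial element. It plays the role of the weak proper discontinuity of \cite{BF}.

\begin{lemma}\label{lem_rigid}
Put $k=(\dim V)^2$. There is $c_1>0$ such that for every $\eta>0$ there are $m_0$ and $j_0$ with the following property. Let $m\geq m_0$ and $j\geq j_0$. With probability at least $1-\eta$, the only $y\in G(F)$ satisfying
$$\hgt(Y_{im}^{-1}\,y\,Y_{im})\leq c_1m\ell\quad\text{for }0\leq i\leq k$$
is the identity.
\end{lemma}

\begin{proof}
Since $G$ has trivial center, an element $y\neq1$ is not a scalar in $\End(V)$. By Schur's lemma it has a nonzero component in some nontrivial summand $W$ of $\End(V)$. We fix $W$, and use row vectors. By (\ref{eq_functorial}), it suffices to find $c_2>0$ such that, with probability as close to $1$ as we wish, no nonzero $x\in W(F)$ satisfies $\hgt(xY_{im})\leq R:=c_2m\ell$ for all $i\leq k$.

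Let $Q_i$ be the set of $x\in W(F)$ with $\hgt(xY_{tm})\leq R$ for $0\leq t\leq i$, and let $U_i$ be its span. The spaces $U_i$ decrease, and $Q_i$ depends only on the first $im$ steps. Since $\dim W\leq k$, if $U_k\neq0$ then $U_{i+1}=U_i\neq0$ for some $i<k$. We bound the probability of this event.

Condition on the first $im$ steps, assume that $U_i\neq0$, and fix a nonzero $x\in Q_i$. If $U_{i+1}=U_i$, then $x$ is a linear combination of linearly independent elements of $Q_{i+1}$. All these vectors have height at most $R$, so by Cramer's rule the coefficients have height at most $C(R+1)$. Multiplying the relation by $Y_{(i+1)m}$, we get
\begin{equation}\label{eq_short}
\hgt(xY_{(i+1)m})\leq C(R+1),
\end{equation}
where $C$ depends only on $\dim W$.

On the other hand, $xY_{(i+1)m}=x'B$, where $x'=xY_{im}$ is fixed and nonzero, and $B$ has the law of $Y_m$. By (\ref{eq_product}),
$$\hgt(x'B)\geq\int\log\frac{\|x'B\|_v}{\|x'\|_v}\,dv.$$
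By Proposition~\ref{prop_LLN} and Markov's inequality, for large $m$ and $j$ the right-hand side is at least $cm\ell/2$, except with probability at most $2\delta/c$. Choose $c_2$ with $Cc_2\leq c/4$. For large $m$, inequality (\ref{eq_short}) then has probability at most $2\delta/c$. Sum over $i$ and $W$, and take $\delta$ small.
\end{proof}

\section{Limits of entropies}

We fix a finitely generated group $\Lambda$ and a positive integer $d$. Homomorphisms $\rho_j$ defined on $\Lambda$ \emph{converge} to a homomorphism $\rho$ if, for each $g\in\Lambda$ and all large $j$, we have $\rho_j(g)=1$ if and only if $\rho(g)=1$. When $\Lambda$ is free, this is convergence of the images as marked groups. It imposes no convergence of matrices.

\begin{theorem}\label{limit}
Let $\rho_j\colon\Lambda\to\GL_d(\CC)$ be completely reducible representations converging to a homomorphism $\rho$ from $\Lambda$ to some group. If $\mu_j\to\mu$ admissibly on $\Lambda$, then
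$$\lim_{j\to\infty}h(\rho_{j*}\mu_j)=h(\rho_*\mu).$$
\end{theorem}

\begin{theorem}\label{well_ordered}
Let $\mu$ be a probability measure on $\Lambda$ with finite second moment, whose support generates $\Lambda$. As $\rho$ runs over the completely reducible representations $\Lambda\to\GL_d(\CC)$, the numbers $h(\rho_*\mu)$ form a compact, well-ordered subset of $\RR$. Furthermore, $H(\rho_*\mu^{*n})/n$ converges to $h(\rho_*\mu)$ uniformly in $\rho$.
\end{theorem}

\begin{theorem}\label{finite}
Let $\mu$ be as in Theorem~\ref{well_ordered}, and suppose that its support generates $\Lambda$ as a semigroup. Fix $a\in\RR$. Among the representations $\rho\colon\Lambda\to\GL_d(\CC)$ such that $h(\rho_*\mu)=a$ and $\rho(\Lambda)$ has no nontrivial amenable normal subgroup, only finitely many kernels occur.
\end{theorem}

Taking a constant sequence of representations in Theorem~\ref{limit}, we obtain the first corollary below. The second follows from Theorem~\ref{well_ordered}, applied to the uniform measures on bases of free groups of rank at most $r$.

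\begin{corollary}\label{continuity}
Let $\Gamma\subset\GL_d(\CC)$ be finitely generated and completely reducible. If $\mu_j\to\mu$ admissibly on $\Gamma$, then $h(\mu_j)\to h(\mu)$. In particular, $h$ is continuous on the measures whose support is a given finite generating set.
\end{corollary}

\begin{corollary}\label{DCC}
Fix $d$ and $r$. Consider the nonempty sets $S\subset\GL_d(\CC)$ with at most $r$ elements that generate a completely reducible group. The asymptotic entropies of the uniform measures on these sets contain no infinite strictly decreasing sequence.
\end{corollary}

Two lemmas are needed for the proofs. The first constructs the generic limit. Given a domain $A$, we call a sequence of ring homomorphisms $\sigma_j\colon A\to\CC$ \emph{generic} if each nonzero $a\in A$ satisfies $\sigma_j(a)\neq0$ for large $j$.

\begin{lemma}\label{lem_generic}
Let $\rho_j\colon\Lambda\to\GL_d(\CC)$ be completely reducible. After passing to a subsequence, there are a finitely generated $\QQ$-algebra $A\subset\CC$, a representation $\rho_\infty\colon\Lambda\to\GL_d(A)$ that is completely reducible over $\CC$, and a generic sequence $\sigma_j\colon A\to\CC$ such that $\rho_j=\sigma_j\circ\rho_\infty$. In particular, $\rho_j$ converges to $\rho_\infty$, and $\ker\rho_\infty\subseteq\ker\rho_j$.
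\end{lemma}

\begin{proof}
Choose $r$ generators of $\Lambda$, and view $\rho_j$ as a point of $\GL_d^r(\CC)$. The coordinate ring $B$ of $\GL_d^r$ over $\QQ$ is countable. We can thus pass to a subsequence along which each element of $B$ either vanishes for all large $j$, or is nonzero for all large $j$. The elements of the first kind form a prime ideal $\mathfrak p$. As $\mathfrak p$ is finitely generated, it vanishes at every $\rho_j$ once we discard finitely many terms. Embed $A=B/\mathfrak p$ in $\CC$. Let $\rho_\infty$ be the tautological point, and let $\sigma_j$ be evaluation at $\rho_j$.

The linear span of the image of a representation is spanned by the words of length at most $d^2$. The representation is completely reducible if and only if the trace form is nondegenerate on this span. Equivalently, the list of these words has the same rank as its Gram matrix. Both ranks are determined by finitely many minors, so they agree for $\rho_\infty$ and $\rho_j$ when $j$ is large.
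\end{proof}

The second lemma is the main estimate. Recovering the position of a walk exactly, at the cost of a little extra information, is the ``pin-down'' idea of Chawla, Forghani, Frisch and Tiozzo \cite{CFFT}. Here it has to be done uniformly in $j$.

\begin{lemma}\label{lem_key}
In Setting~\ref{setting}, for every $\epsilon>0$ there are $n_0$ and $j_0$ such that for $n\geq n_0$ and $j\geq j_0$ we have
$$\lim_{N\to\infty}H(Y_n\mid Y_N)\leq\epsilon n.$$
\end{lemma}

\begin{proof}
We may assume that $\epsilon<1$, and it is enough to get the bound $C\epsilon n$ with $C$ independent of $\epsilon$. Let $k$ and $c_1$ be as in Lemma~\ref{lem_rigid}. Put $m=\lceil\epsilon n\rceil$, and for $0\leq i\leq k$ put
$$t_i=n+im,\qquad B_i=Y_n^{-1}Y_{t_i}.$$
The tuple $B=(B_0,\ldots,B_k)$ has the law of $(Y_0,Y_m,\ldots,Y_{km})$, and $H(B)\leq Cm$.

Fix a small $\eta>0$, take $n$ and $j$ large, and let $N$ and $p_{i,v}$ be given by Lemma~\ref{lem_track}. Call $g\in G(F)$ a \emph{candidate} if
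$$\int\dist(gB_io_v,p_{i,v})\,dv\leq\tfrac12c_1m\ell\quad\text{for }0\leq i\leq k.$$
The set of candidates depends only on $Y_N$ and $B$. By Markov's inequality, $Y_n$ is a candidate except with probability at most
$$\frac{2(k+1)\eta t_k}{c_1m}\leq\frac{C\eta}{\epsilon}.$$
If $g$ and $g'$ are candidates and $y=g^{-1}g'$, then for every $i$ we have
$$\hgt(B_i^{-1}yB_i)\leq\int\dist(gB_io_v,g'B_io_v)\,dv\leq c_1m\ell.$$
So by Lemma~\ref{lem_rigid} there is at most one candidate, except with probability at most $\eta$.

Let $\Omega$ be the event that $Y_n$ is the unique candidate. We choose $\eta$, in terms of $\epsilon$, so that $\PP(\Omega^c)\leq\epsilon^2$. On $\Omega$, the element $Y_n$ is a function of $Y_N$ and $B$. Using (\ref{eq_moment}) and the Cauchy--Schwarz inequality, we get
\begin{align*}
H(Y_n\mid Y_N)&\leq H(B)+\log2+\PP(\Omega^c)\,H(Z_n\mid\Omega^c)\\
&\leq Cm+C+C\,\EE\big(|Z_n|\mathbf 1_{\Omega^c}\big)\leq C\epsilon n+C.
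\end{align*}
This holds for infinitely many $N$, and the limit exists by (\ref{eq_KV}). Taking $n\geq1/\epsilon$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{limit}]
It suffices to show that every subsequence has a further subsequence along which the conclusion holds. So we may use Lemma~\ref{lem_generic}. Then $\ker\rho=\ker\rho_\infty$. We push all measures forward to $\Gamma=\rho_\infty(\Lambda)$, keeping their names. We must show that $h(\sigma_{j*}\mu_j)\to h(\mu)$. Since $h(\sigma_{j*}\mu_j)\leq H(\mu_j^{*n})/n$ for every $n$, Lemma~\ref{lem_basic} i) gives $\limsup_jh(\sigma_{j*}\mu_j)\leq h(\mu)$.

We turn to the lower bound. By Lemma~\ref{lem_basic} ii), we may assume that $\mu(1)>0$ and that the Zariski closure $\mathbf H$ of $\Gamma$ is connected. By complete reducibility, $\mathbf H$ is reductive. Its quotient by its center is a product $G^1\times\cdots\times G^t$ of simple adjoint groups, which we identify with their split forms over $\QQ$. Let
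$$\pi=(\pi^1,\ldots,\pi^t)\colon\Gamma\longrightarrow G^1(\CC)\times\cdots\times G^t(\CC)$$
be the induced map. The group $\ker\pi\cap[\Gamma,\Gamma]$ lies in the center of $[\mathbf H,\mathbf H]$, so it is finite. The image of $\mu^{*n}$ in the abelianization of $\Gamma$ has entropy $O(\log n)$, since its first moment is $O(n)$. Therefore
\begin{equation}\label{eq_adjoint}
h(\mu)=h(\pi_*\mu).
\end{equation}
In particular, there is nothing to prove if $t=0$.

We next specialize to algebraic numbers. The group $\mathbf H$ is defined over the fraction field of $A$. Hence we may assume that the maps $\mathbf H\to G^i$ are given by polynomials in the matrix entries and $\det^{-1}$, with coefficients in a finitely generated domain $A'\supseteq A$ that is algebraic over $A$. There is a nonzero $a\in A$ such that every homomorphism $A\to\CC$ not vanishing at $a$ extends to $A'$. So $\sigma_j$ extends to $A'$ for large $j$. The extensions form a generic sequence, because every nonzero element of $A'$ divides a nonzero element of $A$.

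By the Nullstellensatz, $\sigma_j(A')$ has a homomorphism to $\Qb$ that is nonzero on any prescribed finite set of nonzero elements. Since $A'$ is countable, composing with suitable such homomorphisms gives a generic sequence $\sigma'_j\colon A'\to\Qb$. Put $\pi^i_j=\sigma'_j\circ\pi^i$ and $\pi_j=(\pi_j^1,\ldots,\pi_j^t)$. By construction, $\pi_j$ factors through both $\pi$ and $\sigma_j|_\Gamma$. Conditions a) and b) of Setting~\ref{setting} hold for each $i$, since they ask only that certain nonzero elements of $A'$ remain nonzero.

Let $Z_n$ be the $\mu_j$-walk, and write $Y_n=\pi_j(Z_n)=(Y_n^1,\ldots,Y_n^t)$. Given $\epsilon>0$, fix $n$ so large that Lemma~\ref{lem_key} applies to every factor. By (\ref{eq_KV}), for large $j$ we have
$$H(Y_n)-nh(\pi_{j*}\mu_j)=\lim_NH(Y_n\mid Y_N)\leq\sum_{i=1}^t\lim_NH(Y^i_n\mid Y^i_N)\leq t\epsilon n.$$
The homomorphisms $\pi_j$ converge to $\pi$. Thus for each $g\in\Gamma$, the probability that $Y_n=\pi_j(g)$ tends to the mass of $\pi(g)$ under $\pi_*\mu^{*n}$, and any finitely many distinct atoms remain distinct for large $j$. It follows that $\liminf_jH(Y_n)\geq H(\pi_*\mu^{*n})\geq nh(\pi_*\mu)$. Together with (\ref{eq_adjoint}), this gives
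$$\liminf_jh(\sigma_{j*}\mu_j)\geq\liminf_jh(\pi_{j*}\mu_j)\geq h(\mu)-t\epsilon.$$
As $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{well_ordered}]
Given any sequence of completely reducible representations $\rho_j$, pass to a subsequence with a generic limit $\rho_\infty$. Since $\rho_j$ factors through $\rho_\infty$, we have $h(\rho_{j*}\mu)\leq h(\rho_{\infty*}\mu)$. By Theorem~\ref{limit}, the left-hand side converges to the right-hand side. So every sequence in our set has a subsequence converging to an element of the set that bounds this subsequence from above. This proves compactness, and it excludes strictly decreasing sequences.

If the last assertion fails, there are $\epsilon>0$, representations $\rho_j$ with a generic limit $\rho_\infty$, and integers $n_j\to\infty$ such that
$$H(\rho_{j*}\mu^{*n_j})/n_j\geq h(\rho_{j*}\mu)+\epsilon.$$
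The left-hand side is at most $H(\rho_{\infty*}\mu^{*n_j})/n_j$, which tends to $h(\rho_{\infty*}\mu)$. This contradicts Theorem~\ref{limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
We use the following known fact. Let $\nu$ be a measure of finite entropy whose support generates a countable group $\Gamma$ as a semigroup, and let $N$ be a normal subgroup. If $\nu$ and its image in $\Gamma/N$ have the same asymptotic entropy, then $N$ is amenable. Indeed, the two Poisson boundaries coincide by the entropy criterion of \cite{KV}, and a normal subgroup acting trivially on the Poisson boundary is amenable (see \cite{Kaimanovich2}).

Suppose that representations $\rho_j$ as in the statement have pairwise distinct kernels. The map from $\rho_j(\Lambda)$ to its semisimplification has a unipotent kernel, which is trivial by hypothesis. So we may assume that the $\rho_j$ are completely reducible, and that they have a generic limit $\rho_\infty$. Theorem~\ref{limit} gives $h(\rho_{\infty*}\mu)=a$. Hence the kernel $N_j$ of $\rho_\infty(\Lambda)\to\rho_j(\Lambda)$ is amenable. For every $i$, the image of $N_j$ in $\rho_i(\Lambda)$ is an amenable normal subgroup, so it is trivial. Thus $N_j\subseteq N_i$ for all $i$ and $j$, and all the kernels coincide. This is a contradiction.
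\end{proof}

\begin{example}
The set in Theorem~\ref{well_ordered} can have accumulation points. Let $\Lambda=\PSL_2(\ZZ)$, and let $\mu$ be uniform on a finite symmetric generating set. For $j\geq7$, let $\rho_j$ be the natural map onto the $(2,3,j)$ triangle group in $\PSL_2(\RR)\subset\GL_3(\CC)$. The triangles converge to the one with angles $\pi/2$, $\pi/3$ and $0$, so $\rho_j$ converges to the identity map of $\Lambda$. The entropies $h(\rho_{j*}\mu)$ tend to $h(\mu)$ by Theorem~\ref{limit}, and they take infinitely many values by Theorem~\ref{finite}.
\end{example}

\begin{example}
Theorem~\ref{limit} fails without complete reducibility. Consider the uniform measure on the two affine maps $x\mapsto\lambda x\pm1$, viewed in $\GL_2(\CC)$. If $\lambda$ is a primitive $j$-th root of unity, the group is virtually abelian and the entropy is $0$. As $j\to\infty$, these marked groups converge to the one with $\lambda$ transcendental. There the two maps generate a free semigroup, so the entropy is $\log2$.
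\end{example}

\begin{remark}
One also cannot replace $\CC$ by arbitrary fields. The finite groups $\SL_2(\ZZ/p\ZZ)$ converge to $\SL_2(\ZZ)$, on which every nondegenerate random walk has positive entropy.
\end{remark}

\begin{example}
The bound on the size of $S$ in Corollary~\ref{DCC} is needed, even for a single group. In the free group on $a$ and $b$, let $\mu_N$ be uniform on $\{a^{\pm1},\ldots,a^{\pm N},b^{\pm1}\}$. Among the first $N$ steps, the expected number of steps $b^{\pm1}$ is less than $1$. The position $Z_N$ is determined by the number and the signs of these steps, and by the total exponents of $a$ before, between and after them. These exponents lie in $[-N^2,N^2]$. Hence $H(\mu_N^{*N})=O(\log N)$, and so $h(\mu_N)=O(\log N/N)$. Since the group is not amenable, $h(\mu_N)>0$. These entropies therefore contain a strictly decreasing sequence.
\end{example}

\end{document}
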